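# Weak weak approximation on elliptic K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct infinitely many K3 surfaces $X/\mathbf Q$ for which $X(\mathbf Q)$ is dense in $\prod_{p>p_0}X(\mathbf Q_p)$ for some $p_0$. Skorobogatov's conjecture predicts this for every K3 surface with a rational point, but no example was known. The proof combines descent on the generic fibre of an elliptic pencil with the polynomial method.

## 1. Introduction

A smooth projective variety $X/\mathbf Q$ satisfies *weak weak approximation* if $X(\mathbf Q)$ is dense in $\prod_{v\notin S}X(\mathbf Q_v)$ for some finite set of places $S$.

Skorobogatov [Sk] conjectured that the rational points of a K3 surface are dense in its Brauer–Manin set. The Brauer group is finite modulo constants [SZ], so the conjecture implies weak weak approximation for every K3 surface with a rational point. The set $S$ cannot always be empty: Wittenberg [W] found a transcendental obstruction to weak approximation on an elliptic K3 surface.

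### Previous results

- Swinnerton-Dyer [SD] proved that $X(\mathbf Q)$ is dense in $X(\mathbf Q_2)$ for some diagonal quartics.
- Pannekoek [Pa] gave a Kummer surface with density in $X(\mathbf Q_p)$ for each prime $p\equiv3\pmod 4$, $p>7$. He gave another with simultaneous density at 331 primes.
- Corvaja and Zannier [CZ] proved the Hilbert property, a consequence of weak weak approximation, for a diagonal quartic.
- The strongest results are those of Konstantinou, Navone and Spencer [KNS] on $\mathrm{Kum}(E\times E)$. They prove density at each large prime *separately* when $E$ is non-CM with a rational point of order 2, and at each prime separately for $y^2=x^3-x$. For the other non-CM curves they prove simultaneous density at a specially constructed infinite set of primes.

### New results

We prove simultaneous density at all but finitely many primes. Put
$$(a_1,\dots,a_9)=(1,\,46,\,10,\,55,\,28,\,-8,\,-35,\,-44,\,-53).$$
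Since $\sum a_i=0$, there is a cubic $G\in\mathbf Z[x,y]$ with $G(a,a^3)=\prod_i(a-a_i)$. Let $u=G/(y-x^3)$. For $b\in\mathbf Q$, let $X_b$ be a minimal smooth projective model of the surface
$$u(x,y)=u\bigl(t,\ 1+(1+b+b^2)(t-1)\bigr).$$

**Theorem A.** *For all but finitely many $b\in\mathbf Q$, the surface $X_b$ is a K3 surface satisfying weak weak approximation. These surfaces represent infinitely many isomorphism classes over $\mathbf C$.*

To our knowledge these are also the first smooth projective varieties over a number field that are known to satisfy weak weak approximation without being rationally connected.

Theorem A follows from a general criterion. Let $X/\mathbf Q$ be a K3 surface with two elliptic fibrations $\pi_1,\pi_2:X\to\mathbf P^1$, each with a section over $\mathbf Q$. Their Mordell–Weil groups $\Lambda_1,\Lambda_2$ over $\mathbf Q(t)$ act on $X$ by translations. Let $\Gamma\subset\operatorname{Aut}(X)$ be the group they generate. Assume the following for $i=1,2$.

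- **(H1)** All geometric fibres of $\pi_i$ are integral, at least one is nodal, and $\operatorname{rank}\Lambda_i\ge9$.
- **(H2)** The image of $\Lambda_i$ in the smooth locus of every geometric fibre of $\pi_i$ is infinite. No point is critical for both $\pi_1$ and $\pi_2$.
- **(H3)** The fibration $\pi_i$ has a cuspidal fibre $C_i$ over a rational point. The subgroup $\Lambda_i^0\subset\Lambda_i$ acting trivially on $C_i$ acts nontrivially on every other geometric fibre. The curves $C_1,C_2$ meet transversally at a rational point $x_0$ that is smooth on both.

**Theorem B.** *Under (H1)–(H3) there is $p_0$ such that:*

1. *for each prime $p>p_0$, the group $\Gamma$ acts on $X(\mathbf F_p)$ as the full alternating or symmetric group;*
2. *every $\Gamma$-orbit in $\prod_{p>p_0}X(\mathbf Q_p)$ is dense.*

*In particular, the orbit of $x_0$ is dense, so $X$ satisfies weak weak approximation.*

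We do not compute $p_0$ or the exceptional values of $b$. We say nothing about the omitted places, so we do not obtain the full conjecture of Skorobogatov for these surfaces.

### Method

We regard the K3 surface as an elliptic curve over $\mathbf Q(t)$, perform descent on that curve, and specialize the descent classes to the fibres. Descent on the generic fibre also appears in [W], where the rank is zero. There a 2-descent class not accounted for by sections gives a Brauer class, whose evaluations are characters of the groups of local points of the fibres.

We use descent at all primes $\ell$. When the rank is large, the Kummer classes of the sections show that on at least half of the fibres modulo $p$, no nontrivial character kills all the sections (§3). Each such fibre lies in a single orbit.

We then show that every orbit meets most of these fibres (§§4–5). This uses the descent covers again, together with an adaptation of Lewko's polynomial method [Lew]. The cuspidal fibres let us pass to prime powers and to several primes (§§6–7).

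Moving along two fibrations is the strategy of [SD] and, modulo $p$, of Bourgain–Gamburd–Sarnak [BGS]. See [FLST] for the orbit problem on K3 surfaces. Separating primes by means of alternating groups follows Meiri–Puder [MP].

## 2. Conventions and two lemmas

In §§2–7 we assume (H1)–(H3). Spread out all the data over some $\mathbf Z[1/N_0]$, and let $p$ be a sufficiently large prime. Implied constants depend only on $(X,\pi_1,\pi_2)$.

Put $d=C_1\cdot C_2>0$. Since the fibres are integral, each fibre of one fibration maps with degree $d$ to the base of the other. A singular fibre of $\pi_i$ has exactly one singular point, which is fixed by $\Lambda_i$.

In §§2–5, $E_t$ denotes a *smooth* fibre of $\pi_1$ modulo $p$. For $t\in\mathbf P^1(\mathbf F_p)$, let $H_t\subset E_t(\mathbf F_p)$ be the image of $\Lambda_1$. The $\Lambda_1$-orbits on $E_t(\mathbf F_p)$ are the cosets of $H_t$. Every statement also holds with the two fibrations exchanged.

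By Shioda's formula [Sh], a nonzero section $\sigma$ over $\mathbf C$ has canonical height $4+2(\sigma\cdot O)$, where $O$ is the zero section. In particular, the Mordell–Weil group over $\mathbf C(t)$ is torsion-free. Fix a basis $\sigma_1,\sigma_2,\dots$ of $\Lambda_1$.

**Lemma 1.** *For $m\ge1$, there are $O(m^{11/9})$ values of $t$ with $|H_t|\le m$.*

*Proof.* This is the argument of Gupta–Murty [GM]. Put $R=\lfloor m^{1/9}\rfloor$. If $|H_t|\le m$, the pigeonhole principle gives a nonzero section $\sigma=\sum_{j\le 9}n_j\sigma_j$ with $|n_j|\le R$ and $\sigma(t)=0$.

The height is a quadratic form, so $0\le\sigma\cdot O\ll R^2$. Since $O^2=-2$, the curves $\sigma$ and $O$ remain distinct modulo $p$, and they meet in $O(R^2)$ points. There are $O(R^9)$ choices of $\sigma$. ∎

**Lemma 2** (Lang). *Let $E/\mathbf F_p$ be an elliptic curve and $H\subset E(\mathbf F_p)$ a subgroup of index $i$. There is a separable isogeny $\psi:E'\to E$ over $\mathbf F_p$ of degree $i$, with kernel contained in $E'(\mathbf F_p)$, such that $\psi(E'(\mathbf F_p))=H$.*

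*Proof.* Factor $\mathrm{Frob}-1$ as $E\to E/H\xrightarrow{\psi}E$. The class of a point $y$ in $E/H$ is rational exactly when $\mathrm{Frob}(y)-y\in H$. ∎

## 3. Descent on the generic fibre

**Proposition 3.** *We have $H_t=E_t(\mathbf F_p)$ for at least $p/2$ values of $t$.*

*Proof.* Let $E$ be the generic fibre over $L=\mathbf C(t)$, and let $\ell$ be any prime.

*Monodromy.* The group $\operatorname{Gal}(L(E[\ell])/L)\subset\mathrm{SL}_2(\mathbf F_\ell)$ contains a transvection from each nodal fibre. Suppose it preserves a line $K$. At every nodal fibre, $K$ must be the subgroup $\mu_\ell$ of the Tate curve. Hence $\deg j(E/K)=\ell\deg j(E)>0$. This is impossible, because the two $j$-maps on $X_0(\ell)$ have the same degree. So the group contains transvections with distinct axes, and it equals $\mathrm{SL}_2(\mathbf F_\ell)$.

*Kummer classes.* Since $E(L)$ is torsion-free, a section with a nonzero multiple in $\Lambda_1$ is fixed by $\operatorname{Aut}(\mathbf C)$ and so lies in $\Lambda_1$. Thus $\sigma_1,\sigma_2$ have independent images under the descent map
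$$E(L)/\ell E(L)\hookrightarrow H^1(L,E[\ell]).$$

The group $\mathrm{SL}_2(\mathbf F_\ell)$ has a normal subgroup of order prime to $\ell$ with no nonzero fixed vector: take order 2 for odd $\ell$, and order 3 for $\ell=2$. So $H^1(\mathrm{SL}_2(\mathbf F_\ell),E[\ell])=0$, and the two classes remain independent over $L(E[\ell])$.

They define a homomorphism from the absolute Galois group of $L(E[\ell])$ to $E[\ell]^2$. Its image is an $\mathrm{SL}_2(\mathbf F_\ell)$-submodule. Since $E[\ell]$ is absolutely simple, a proper submodule would give a linear relation between the two classes. Hence the homomorphism is surjective.

*A cover of the base.* Over the locus of smooth fibres, let $Y_\ell$ parametrize tuples $(t,K,Q_1,Q_2)$ as follows. The subgroup $K$ of the fibre has order $\ell$, and $Q_j$ is a point of the quotient by $K$ that maps to $\sigma_j(t)$ under the dual isogeny.

This is a finite étale cover of degree $(\ell+1)\ell^2$. By the preceding paragraphs it is connected over $\mathbf C$. It has at most 24 branch points, so its genus is $O(\ell^3)$.

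We may assume that the reduced discriminant locus is finite étale over $\mathbf Z[1/N_0]$. By Abhyankar's lemma [SGA1, XIII], $Y_\ell$ then has a smooth proper compactification over $\mathbf Z[1/N_0\ell]$. So for $p\nmid N_0\ell$ its reduction is geometrically connected and has the same genus.

*Counting.* Suppose that $\ell\ne p$ divides the index of $H_t$. Then $H_t$ lies in a subgroup of index $\ell$, and Lemma 2 gives at least $\ell^2$ points of $Y_\ell(\mathbf F_p)$ above $t$. By Weil's bound, the number of such $t$ is at most $p/\ell^2+O(\ell\sqrt p)$.

By Lemma 1, the index of $H_t$ is at most $2p^{1/5}$ for all but $O(p^{44/45})$ values of $t$. So the number of $t$ with $H_t\neq E_t(\mathbf F_p)$ is at most
$$O(p^{44/45})+\sum_{\ell\le2p^{1/5}}\bigl(p/\ell^2+O(\ell\sqrt p)\bigr)\le0.46\,p+o(p).\qquad∎$$

## 4. Two expansion estimates

Let $k=\overline{\mathbf F}_p$. Let $\Sigma_t\subset\mathbf P^1(k)$ be the branch locus of $\pi_2|_{E_t}$. Since $d<p$, this map is separable, and its ramification locus is nonempty and has $O(1)$ points. We also have:

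$$\text{each }s\in\mathbf P^1(k)\text{ lies in }\Sigma_t\text{ for only }O(1)\text{ values of }t. \tag{1}$$

Indeed, a ramification point of $\pi_2|_{E_t}$ above $s$ is either the singular point of the integral curve $\pi_2^{-1}(s)$, or a ramification point of the degree $d$ map $\pi_1$ on that curve.

Throughout this section, $\mathcal T\subset\mathbf P^1(\mathbf F_p)$ is a set of $T\ge1$ values with $E_t$ smooth and $|H_t|\ge m$. For each $t\in\mathcal T$ we choose a coset $K_t$ of $H_t$. Finally, $A\subset\mathbf P^1(\mathbf F_p)$ is a set of size $n$ that contains every $\pi_2(K_t)$. Note that $m\le dn$.

**Proposition 4.** *We have*
$$\frac1n\le\frac1p+O\Bigl(\frac{\sqrt p}{m^2}+\frac1{Tm}\Bigr).$$

*Proof.* Let $\nu_t$ be the image under $\pi_2$ of the uniform probability measure on $K_t$. For all $t,t'$,
$$\langle\nu_t,\nu_{t'}\rangle:=\sum_s\nu_t(s)\nu_{t'}(s)\le d/m.$$
By (1), all but $O(T)$ pairs $(t,t')$ satisfy $\Sigma_t\cap\Sigma_{t'}=\emptyset$. Fix such a pair.

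Compose the isogenies of Lemma 2 with translations. This gives étale covers $E_t'\to E_t$ and $E_{t'}'\to E_{t'}$, of degrees $i,i'\ll p/m$, whose rational points map uniformly onto $K_t$ and $K_{t'}$. Form $Y=E_t'\times_{\mathbf P^1}E_{t'}'$ using $\pi_2$.

The two branch loci are disjoint, so $Y$ is smooth. It is geometrically connected, because the intersection of the two Galois closures is unramified over $\mathbf P^1_k$ and hence trivial. It is étale of degree $ii'$ over $E_t\times_{\mathbf P^1}E_{t'}$, which has bounded genus. So $Y$ has genus $O(ii')$, and Weil's bound gives
$$\langle\nu_t,\nu_{t'}\rangle=\frac{|Y(\mathbf F_p)|}{|E_t'(\mathbf F_p)|\,|E_{t'}'(\mathbf F_p)|}=\frac1p+O\bigl(ii'p^{-3/2}\bigr)=\frac1p+O\Bigl(\frac{\sqrt p}{m^2}\Bigr).$$

The probability measure $\nu=T^{-1}\sum_t\nu_t$ is supported on $A$, so $\langle\nu,\nu\rangle\ge1/n$. Expanding $\langle\nu,\nu\rangle$ gives the result. ∎

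The next estimate handles small cosets. Its configuration is modelled on Elekes's sum-product argument [El]. Its proof adapts Lewko's interpolation and contact argument for lines [Lew]; see [Le] for another extension of that argument to algebraic families.

**Proposition 5.** *There is a constant $m_0$ such that, if $m\ge m_0$, then*
$$Tm^4\ll n^4\qquad\text{or}\qquad pm\ll n^2.$$

*Proof.* The first inequality is trivial for $T=1$, so we may discard $t=\infty$ from $\mathcal T$.

*Step 1: a threefold with a vector field.* Consider triples $(t,x,h)$ with $t\in\mathbf A^1$, $E_t$ smooth and $x,h\in E_t$. Define functions
$$a=\pi_2(x),\qquad b=\pi_2(x+h),\qquad w=\text{the Weierstrass abscissa of }h.$$
Let $V$ be the open set where $2h\ne0$ and neither $x$ nor $x+h$ is a pole or a ramification point of $\pi_2|_{E_t}$. It is affine, being the complement of a relatively ample divisor over an affine base.

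Both $(t,a,b)$ and $(t,a,w)$ are étale coordinates on $V$. Let $\partial$ be the vector field with
$$\partial t=1,\qquad\partial a=\partial b=0.$$

All of this is defined over $\mathbf Q$. Fix a closed embedding of $V$ in affine space, independent of $p$, whose coordinates include $t,a,b,w$. Degrees below refer to this embedding. The derivation $\partial$ raises the degree of a polynomial by $O(1)$.

For fixed $(t,h)$ with $2h\ne0$, let $L_{t,h}\subset V$ be the curve on which only $x$ varies. It is $E_t$ with $O(1)$ points removed, and it has degree $O(1)$.

*Step 2: marked pairs.* Call $(t,h)$ *marked* if $t\in\mathcal T$, $h\in H_t$, $2h\neq0$, and translation by $h$ does not preserve the ramification locus of $\pi_2|_{E_t}$. The last two conditions exclude $O(1)$ elements of each $H_t$. So there are $\gg Tm$ marked pairs.

Let $W_{t,h}\subset\mathbf P^1\times\mathbf P^1$ be the image of $E_t$ under $x\mapsto(\pi_2(x),\pi_2(x+h))$. We claim that a given curve $W$ arises from only $O(1)$ marked pairs.

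Suppose first that the first projection of $W=W_{t,h}$ has degree one. Then so does the second, and $\pi_2(x+h)$ is a Möbius transform of $\pi_2(x)$. Translation by $h$ then preserves the ramification locus, contrary to the marking.

So the first projection from the normalization of $W$ has a branch point $s$. Every marked pair giving $W$ has $s\in\Sigma_t$, which by (1) leaves $O(1)$ values of $t$. Given $t$, fix $x\in E_t$. There are at most $d$ possibilities for $\pi_2(x+h)$, hence at most $d^2$ for $h$. This proves the claim.

*Step 3: interpolation.* Choose a small constant $\varepsilon>0$ and a large constant $C$. Put
$$J=\lfloor\varepsilon m\rfloor,\qquad D=\lceil Cn^2/J\rceil.$$
For $m_0$ large we have $1\le J<p$ and $J\ll D\ll n^2/m$. Let $\varepsilon'>0$ be another small constant. If $D\ge\varepsilon'p$, the second alternative of the proposition holds. So assume $D<\varepsilon'p$.

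For $\alpha,\beta\in A\setminus\{\infty\}$, the curve $M_{\alpha,\beta}=\{a=\alpha,\ b=\beta\}\subset V$ is smooth of degree $O(1)$. Consider polynomials $F\in k[t,w,a]$ with
$$\deg_tF\le D,\qquad\deg_wF\le D,\qquad\deg_aF\le J.$$
They form a space of dimension greater than $D^2J\ge Cn^2D$. Vanishing on one curve $M_{\alpha,\beta}$ imposes $O(D)$ linear conditions. So for $C$ large, some nonzero $F$ vanishes on all these curves. Removing repeated factors, we may take $F$ squarefree.

*Step 4: forced vanishing.* The field $\partial$ is tangent to each $M_{\alpha,\beta}$, so every $\partial^jF$ vanishes on these curves.

Let $(t,h)$ be marked and $0\le j\le J$. On $L_{t,h}$ the functions $t$ and $w$ are constant. By the chain rule, the restriction of $\partial^jF$ to $L_{t,h}$ is therefore given by a polynomial of degree $O(J)$. If it is nonzero, it has $O(J)$ zeros.

On the other hand, $x\in K_t$ implies $x+h\in K_t$. So $L_{t,h}$ contains at least $m-O(1)$ points of the curves $M_{\alpha,\beta}$. For $\varepsilon$ small and $m_0$ large, it follows that
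$$\partial^jF=0\ \text{ on }L_{t,h}\qquad(0\le j\le J). \tag{2}$$

*Step 5: a general slice.* Choose $\alpha\in k$ such that:

- $F(t,w,\alpha)$ is nonzero and squarefree;
- each marked $L_{t,h}$ contains a point $P_{t,h}$ with $a=\alpha$;
- distinct curves $W_{t,h}$ have no common point with first coordinate $\alpha$.

Each condition excludes finitely many $\alpha$. For the first, note that $D<p$, so each irreducible factor of $F$ involving $t$ or $w$ has a nonzero partial derivative in that variable.

The surface $S=\{a=\alpha\}\subset V$ is smooth of degree $O(1)$, and $\partial$ is tangent to it. Since $(t,w)$ are étale coordinates on $S$, the equation $F=0$ defines a *reduced* curve $Z\subset S$ of degree $O(D)$. By (2), all the points $P_{t,h}$ lie on $Z$.

Suppose $\partial F$ vanishes on a component of $Z$. As $Z$ is reduced, $\partial$ is generically tangent to that component, so $db=0$ on it. If $b$ were nonconstant there, it would have degree $O(D)$, which is less than $p$ for $\varepsilon'$ small, and so $db\ne0$. Hence $b$ is constant on the component. All points $P_{t,h}$ on it then give the same curve $W_{t,h}$, and by Step 2 there are $O(1)$ of them. Together, such components contain $O(D)$ of the points $P_{t,h}$.

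Every other $P_{t,h}$ is an isolated common zero of $F$ and $\partial F$ on $S$. Take formal coordinates $(t-t_0,b-b_0)$ there, so that $\partial=\partial/\partial t$. By (2) and $J<p$,
$$(F,\partial F)\subset\bigl(b-b_0,\ (t-t_0)^J\bigr).$$
So the intersection multiplicity is at least $J$. By Bézout's inequality [Fu, §12.3], the multiplicities at isolated common zeros sum to $O(D^2)$. Therefore
$$Tm\ll D+D^2/J\ll n^4/m^3.\qquad∎$$

## 5. Transitivity modulo $p$

**Proposition 6.** *For all large $p$, the group $\Gamma$ is transitive on $X(\mathbf F_p)$.*

*Proof.* Let $\mathcal O$ be an orbit and put $n_i=|\pi_i(\mathcal O)|$. By symmetry assume $n_1\ge n_2$. Let $n_0$ be a large constant, independent of $p$.

*Large orbits.* Suppose $n_1\ge n_0$. Put $m=c\,n_1^{9/11}$ with $c>0$ a small constant. By Lemma 1, at least $n_1/2$ values $t\in\pi_1(\mathcal O)$ have $E_t$ smooth and $|H_t|\ge m$. Take these as $\mathcal T$, choose cosets $K_t\subset\mathcal O$, and put $A=\pi_2(\mathcal O)$.

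The first alternative of Proposition 5 gives $n_1^{47/11}\ll n_1^4$, which is false for $n_0$ large. So the second holds, and
$$n_1\gg p^{11/13}.$$
Consequently
$$\frac{\sqrt p}{m^2}+\frac1{Tm}\ll\frac{p^{1/2-7/13}}{n_1}\le\frac{p^{-1/26}}{n_2}.$$
Proposition 4 now gives $n_2\ge(1-O(p^{-1/26}))p$.

Thus both projections of $\mathcal O$ have at least $0.9p$ elements. By Proposition 3, any two orbits with this property meet a common fibre $E_t$ on which $\Lambda_1$ is transitive. So there is at most one such orbit.

*Small orbits.* Any other orbit has at most $M=dn_0^2$ points. It is then fixed pointwise by the subgroups $M!\,\Lambda_1$ and $M!\,\Lambda_2$. Their common fixed locus is a closed subscheme of the model over $\mathbf Z[1/N_0]$, independent of $p$.

By (H2), a point of this locus in characteristic zero would be critical for both fibrations, and there is no such point. So the locus is empty modulo every large $p$. ∎

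## 6. The alternating group

Let $B_i$ be the set of smooth $\mathbf F_p$-points of $C_i$. It is a cyclic group of order $p$.

In characteristic zero the smooth locus of $C_i$ is $\mathbf G_a$. The image of $\Lambda_i$ in $\mathbf G_a(\mathbf Q)$ is finitely generated and nonzero, hence infinite cyclic. Write $\Lambda_i=\Lambda_i^0\oplus\mathbf Z\lambda_i$. For large $p$, the element $\lambda_i$ acts on $B_i$ as a $p$-cycle.

By (H3), the common zero locus in $\mathbf P^1$ of the sections in $\Lambda_i^0$ is a single point. This remains true modulo large $p$. So $C_i$ is the only fibre modulo $p$ on which $\Lambda_i^0$ acts trivially.

**Lemma 7.** *If $y\in X(\mathbf F_p)\setminus B_i$, the stabilizer of $y$ in $\Lambda_i$ is transitive on $B_i$.*

*Proof.* Otherwise the stabilizer lies in the index $p$ subgroup $\Lambda_i^0+p\Lambda_i$. Then $y$ is not critical, so it is a smooth point of a fibre other than $C_i$. Its $\Lambda_i$-orbit has size divisible by $p$ and less than $2p$. Hence its stabilizer equals $\Lambda_i^0+p\Lambda_i$. So $\Lambda_i^0$ acts trivially on that fibre, a contradiction. ∎

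**Proof of Theorem B(1).** We first show that $\Gamma$ is 2-transitive.

Call the $\Gamma$-translates of $B_1$ and $B_2$ *lines*. They cover $X(\mathbf F_p)$ by Proposition 6. Being joined by a chain of lines is a $\Gamma$-invariant equivalence relation. The class of $x_0$ contains $B_1$ and $B_2$, so it is stable under $\Lambda_1$ and $\Lambda_2$. It is therefore all of $X(\mathbf F_p)$.

Given $x\ne y$, take a chain of lines from $x$ to $y$ in which only the last line contains $y$. By Lemma 7 and its conjugates, we can move $x$ along the chain while fixing $y$. So every ordered pair of distinct points is $\Gamma$-equivalent to a pair in $B_1$ or a pair in $B_2$.

Put $I=B_1\cap B_2$. Then $1\le|I|\le d<p$, so no nonzero translation of $B_i$ preserves $I$. Fix $x_i\in B_i\setminus I$.

- A pair $(x,y)$ in $B_1$ can be translated so that $x\notin I$ and $y\in I$. By Lemma 7 we can move $y$ to $x_2$ while fixing $x$, and then $x$ to $x_1$ while fixing $x_2$.
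- A pair $(x,y)$ in $B_2$ can be translated so that $x\in I$ and $y\notin I$. We then move $x$ to $x_1$, and then $y$ to $x_2$.

So every pair is equivalent to $(x_1,x_2)$.

Next, let $g$ be the $p$-primary part of the permutation $\lambda_1$ of $X(\mathbf F_p)$. It is nontrivial on $B_1$. It acts trivially on every smooth fibre whose number of points differs from $p$.

Only $O(\sqrt p\log^2p)$ isomorphism classes of elliptic curves over $\mathbf F_p$ have a prescribed number of points [Len, Prop. 1.9]. The $j$-map of $\pi_1$ is nonconstant of degree at most 24. So $g$ moves $o(p^2)$ points, while $|X(\mathbf F_p)|\sim p^2$.

Bochert's theorem [DM, Thm. 5.4A] says that in a 2-transitive group of large degree $n$ not containing the alternating group, every nonidentity element moves at least $n/4$ points. Hence the image of $\Gamma$ contains the alternating group. ∎

We record one more fact. The points fixed by $\Lambda_1^0$ are those of $C_1$ and the critical points of $\pi_1$. Exactly $p$ of them are moved by $\lambda_1$. Therefore:

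$$\text{for distinct large primes }p,q,\text{ the }\Gamma\text{-sets }X(\mathbf F_p)\text{ and }X(\mathbf F_q)\text{ are not isomorphic.} \tag{3}$$

## 7. Prime powers and several primes

The following lemma is known [Pa]. We include a proof, which also covers a singular generic fibre.

**Lemma 8.** *Let $p>7$. For a Weierstrass cubic over $\mathbf Z_p$ with cuspidal reduction, the group $\mathcal G$ of points with smooth reduction is isomorphic to $\mathbf Z_p$.*

*Proof.* Write the cubic as $y^2=x^3+Ax+B$ with $A,B\in p\mathbf Z_p$. Adjoin $\varpi$ with $\varpi^6=p$, and substitute $(x,y)=(\varpi^2x',\varpi^3y')$. The new equation is integral.

Nonzero points of $\mathcal G$ have $v(x)\le0$, hence $v(x')<0$. So $\mathcal G$ embeds in the formal group of the new equation. That group is torsion-free because $6<p-1$ [Si, IV.6.1]. Thus $\mathcal G$ is a torsion-free extension of $\mathbf F_p$ by $\mathbf Z_p$. ∎

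**Lemma 9.** *For large $p$, a normal subgroup $N\subset\Gamma$ that is transitive on $X(\mathbf F_p)$ is transitive on $X(\mathbf Z/p^r)$ for all $r\ge1$.*

*Proof.* We use induction on $r$, so let $r\ge2$. For $i=1,2$, choose a smooth fibre of $\pi_i$ over $\mathbf F_p$ whose order $e_i$ is prime to $p$. Such fibres exist by the count in §6. Put $g_i=e_ip^{r-1}\lambda_i\in\Lambda_i$.

A fibre over $\mathbf Z/p^r$ lifting the chosen one has $e_ip^{r-1}$ points. So $g_i$ fixes every point of $X(\mathbf Z/p^r)$ that reduces to the chosen fibre. Every $N$-orbit contains such a point. Since $N$ is normal, $g_i$ therefore preserves every $N$-orbit.

By induction, every $N$-orbit contains a point congruent to $x_0$ modulo $p^{r-1}$. Let $y,y'\in X(\mathbf Z_p)$ lift two such points. By (H3), the map $(\pi_1,\pi_2)$ is étale at $x_0$ modulo $p$. So there is $z\in X(\mathbf Z_p)$ with
$$z\equiv x_0\pmod{p^{r-1}},\qquad\pi_1(z)=\pi_1(y),\qquad\pi_2(z)=\pi_2(y').$$

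Apply Lemma 8 to the $\pi_1$-fibre through $y$ and $z$. The section $\lambda_1$ has nonzero reduction, so it topologically generates $\mathcal G\cong\mathbf Z_p$. The kernel of reduction modulo $p^{r-1}$ has index $p^{r-1}$, so it is topologically generated by $g_1$. It contains $z-y$.

Hence a power of $g_1$ takes $y$ to $z$ modulo $p^r$. Likewise a power of $g_2$ takes $z$ to $y'$ modulo $p^r$. So there is only one $N$-orbit. ∎

**Proof of Theorem B(2).** It suffices to show that $\Gamma$ is transitive on $\prod_{q\in S}X(\mathbf Z/q^r)$ for every $r$ and every finite set $S$ of large primes. We use induction on $|S|$.

Let $G_q$ be the image of $\Gamma$ in $\operatorname{Sym}(X(\mathbf F_q))$. Let $M_q$ and $N_q$ be the kernels of the actions on $X(\mathbf F_q)$ and $X(\mathbf Z/q^r)$ respectively. Let $p$ be the largest prime in $S$, and put $\mathfrak A=\operatorname{Alt}(X(\mathbf F_p))$. By part (1), a normal subgroup of $G_p$ is either trivial or contains $\mathfrak A$.

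We claim that for $q\in S\setminus\{p\}$, the image of $N_q$ in $G_p$ contains $\mathfrak A$. Suppose instead that it is trivial.

For $j\ge2$, an automorphism fixing a point modulo $q^{j-1}$ acts affinely on its lifts modulo $q^j$. So $M_q/N_q$ has a normal series whose factors embed in powers of $\mathrm{AGL}_2(\mathbf F_q)$. Its composition factors therefore have order at most $q^6<|\mathfrak A|$. It follows that $M_q$ also has trivial image in $G_p$.

We obtain a surjection $G_q\to G_p$ compatible with $\Gamma$. It is an isomorphism, because proper quotients of $G_q$ have order at most 2. An isomorphism between alternating or symmetric groups of degree at least 7 is induced by a bijection of the underlying sets. This contradicts (3) and proves the claim.

Put $N=\bigcap_{q\in S\setminus\{p\}}N_q$, with $N=\Gamma$ if $S=\{p\}$. This group contains the iterated commutator of the $N_q$. Since $\mathfrak A$ is perfect, the image of $N$ contains $\mathfrak A$. By Lemma 9, $N$ is transitive on $X(\mathbf Z/p^r)$. It acts trivially on the other factors, which completes the induction. ∎

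## 8. Proof of Theorem A

We verify (H1)–(H3) for $X_b$, excluding finitely many $b$ as needed.

### 8.1. The pencil of cubics

Let $C_0$ be the projective cuspidal cubic $y=x^3$. Its smooth locus is identified with $\mathbf G_a$ by $a\mapsto(a,a^3)$. Three points are collinear exactly when their parameters sum to zero.

The pencil spanned by $G$ and $y-x^3$ has the nine simple base points $P_i=(a_i,a_i^3)$. Blowing them up gives a rational elliptic surface $u:R\to\mathbf P^1$, whose fibres are the members of the pencil. We need four facts.

**(a) All members are integral.** A line contained in a member would pass through three of the $P_i$. But all $a_i\equiv1\pmod9$, so no three sum to zero.

By the Shioda–Tate formula [Sh], the geometric Mordell–Weil group therefore has rank 8. The classes $P_i-P_j$ generate a subgroup of finite index.

**(b) Some member is nodal.** Otherwise $j$ has no poles, and the cuspidal fibre forces $j=0$. The resulting automorphism of order 3 acts on the smooth locus $\mathbf G_a$ of $C_0$ by a primitive cube root of unity. It must preserve the $\mathbf Q$-span of the specialized sections. This span is the line $\mathbf Q$ spanned by the $a_i-a_j$, a contradiction.

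**(c) On every member, $P_1-P_2$ or $P_3-P_4$ has infinite order.** Write the member as $\mu G+\nu(y-x^3)=0$ over the ring of integers $\mathfrak o$ of a finite extension of $\mathbf Q_5$, with $\mu$ or $\nu$ a unit. The reduction of this equation is nonzero. Modulo 5,
$$P_1\equiv P_2\equiv(1,1),\qquad P_3\equiv P_4\equiv(0,0).$$

Suppose the reduction is singular at both points. Then $\mu$ is a unit, and the reduction contains the line $y=x$, hence the point $(-1,-1)$. This forces $\prod_i(-1-a_i)\equiv0\pmod 5$. But no $a_i$ is congruent to $-1$ modulo 5.

So the reduction is smooth at one of the two points, say at $(1,1)$. The other case is identical. For any flat family of plane cubics, $\operatorname{Pic}^0$ is the smooth locus of a Weierstrass cubic [ARVT]. The class $P_1-P_2$ is a nonzero $\mathfrak o$-point of this group and is trivial modulo 5. It lies in the formal group on $5\mathfrak o$, which is torsion-free [Si, IV.6.1].

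**(d) The class $P_1+P_4-P_2-P_3$ vanishes on $C_0$ and on no other member.** We have $a_1+a_4=a_2+a_3=56$. So the class vanishes on $C_0$, and the lines $P_1P_4$ and $P_2P_3$ meet at the point of $C_0$ with parameter $-56$. This is not a base point. If the class vanishes on a member, the two lines have the same third intersection with that member. The member then passes through this point, so it is $C_0$.

### 8.2. The first fibration

Projection from $P_1$, together with $u$, gives a finite double cover $R\to\mathbf P^1\times\mathbf P^1$. Its branch curve $\mathcal B$ has degree 4 in the first coordinate and degree 2 in the second. It is smooth because $R$ is smooth, and it is connected because it is ample. So it is irreducible.

Let $D$ be the line through $P_1$ and $(b,b^3)$, namely $y=1+(1+b+b^2)(x-1)$. Its third intersection with $C_0$ has parameter $b'=-1-b$. We identify lines with their strict transforms in $R$.

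For all but finitely many $b$, the line $D$ contains no other base point, and $u|_D$ has degree 2. Its two branch points are given by the points of $\mathcal B$ above the parameter of $D$. Since $\mathcal B$ is irreducible, they avoid any prescribed finite set for all but finitely many $b$. We may therefore assume that the corresponding members are smooth. In particular $b\ne b'$.

Then
$$X=R\times_{\mathbf P^1}D$$
is a double cover of $R$ branched along two smooth fibres. It is a K3 surface, and it is the surface $X_b$. Let $\pi_1:X\to D\cong\mathbf P^1$ be the projection, $\iota$ the covering involution, and $\Delta$ the diagonal section.

The translations coming from $R$ commute with $\iota$. Let $\delta$ be the translation taking $\iota\Delta$ to $\Delta$. It is nonzero, and conjugation by $\iota$ inverts it. The fibres are integral, so $\Lambda_1$ is torsion-free by the height formula. Hence $\operatorname{rank}\Lambda_1\ge8+1$. Together with (a)–(c), this proves (H1) and the first part of (H2) for $\pi_1$.

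There are two fibres above $C_0$. Let $C_1$ be the one over $(b,b^3)\in D$ and $C_1'$ the other. By (d), the group $\Lambda_1^0$ acts nontrivially on every fibre other than these two.

Identify both fibres with $C_0$. Then $P_1-P_2$ specializes to $-45$ on both. The translation $\delta$ specializes to $b-b'$ on $C_1$ and to $b'-b$ on $C_1'$. So some integer combination of these two elements vanishes on $C_1$ but not on $C_1'$. This proves the condition on $\Lambda_1^0$ in (H3).

### 8.3. The second fibration

The lines through $P_2$ pull back to a genus one fibration on $X$, because a general such line meets the two branch fibres in four points. The curve $\Delta$ is a section of this fibration. Let $\varphi\in\operatorname{Aut}(X)$ be fibrewise inversion with origin $\Delta$. It is defined over $\mathbf Q$. Put
$$\pi_2=\pi_1\circ\varphi,\qquad C_2=\varphi(C_1),\qquad x_0=\Delta\cap C_1.$$
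The fibration $\pi_2$ inherits every property proved above for $\pi_1$. Two conditions remain.

**Transversality.** The involution $\varphi$ fixes $x_0$. Its differential there has eigenvalue $+1$ along $\Delta$, and eigenvalue $-1$ along the preimage of the line joining $P_2$ to $(b,b^3)$.

The fibre $C_1$ is transverse to the section $\Delta$. It is also transverse to the second direction if $b\ne a_2$ and $2b+a_2\ne0$, since $X\to R$ is étale at $x_0$. So the tangent line of $C_1$ is not an eigenline. Hence $C_1$ and $C_2$ meet transversally at $x_0$.

**No common critical point.** Suppose $\varphi(x)=x'$, where $x$ and $x'$ are critical for $\pi_1$. Their images in $R$ are singular points of members and lie on the same line $L$ through $P_2$. Only finitely many lines through $P_2$ contain such a point, and they do not depend on $b$. So we may fix $L$ and show that only finitely many $b$ can occur.

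By Bézout's theorem and (a), $L$ contains no base point other than $P_2$. Thus $u|_L$ has degree 2. Over $\overline{\mathbf Q}$, choose coordinates $z$ on $L$ and $v$ on the base of $u$ so that this map is $v=z^2$. The images of $x$ and $x'$ are ramification points, so they have $z\in\{0,\infty\}$.

Parametrize the lines $D$ through $P_1$ by $\zeta=z(D\cap L)$. The map $b\mapsto\zeta$ is finite-to-one. In these coordinates $\mathcal B$ has an equation
$$q_2(\zeta)v^2+q_1(\zeta)v+q_0(\zeta)=0,\qquad\deg q_j\le4.$$
Its roots $v_1,v_2$ are the branch points of $u|_D$. We may assume that they are distinct, finite and nonzero. The preimage of $L$ in $X$ is then the smooth genus one curve
$$\widetilde L:\quad w^2=(z^2-v_1)(z^2-v_2).$$

Choose $c$ with $c^2=v_1v_2$. The three involutions
$$(z,w)\mapsto(z,-w),\qquad(z,w)\mapsto(-z,w),\qquad(z,w)\mapsto(c/z,\,cw/z^2)$$
generate a group $\Omega\cong(\mathbf Z/2)^3$. Such a group consists of the four translations by 2-torsion points and four reflections, that is, maps $P\mapsto Q-P$.

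The four points above $z=0,\infty$ are the fixed points of the reflection $(z,w)\mapsto(-z,w)$. So the 2-torsion translations permute them transitively, and $\Omega$ contains a reflection taking $x$ to $x'$. A reflection is determined by the image of one point. Hence $\varphi|_{\widetilde L}\in\Omega$.

Now $\varphi$ fixes the point $\Delta\cap\widetilde L$, where $z=\zeta$. Inspecting the fixed points of the nontrivial elements of $\Omega$ gives
$$\zeta\in\{0,\infty\},\qquad\text{or}\qquad\zeta^2\in\{v_1,v_2\},\qquad\text{or}\qquad\zeta^4=v_1v_2.$$

The second condition says that $(\zeta,\zeta^2)\in\mathcal B$. It holds for only finitely many $\zeta$, because $\mathcal B$ is irreducible of degree 2 in $v$.

The third condition says that $q_0(\zeta)=\zeta^4q_2(\zeta)$. If this held identically, $q_0$ would be a constant multiple of $\zeta^4$. The member $v=0$ is the double cover of the $\zeta$-line defined by $q_0$, so it would not be integral, contradicting (a).

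So only finitely many $b$ occur. This completes the verification of (H1)–(H3), and Theorem B gives weak weak approximation for $X_b$.

### 8.4. Infinitely many surfaces

The critical values of the $j$-map of $\pi_1$ include the $j$-invariants of the two branch fibres. By (b) and the irreducibility of $\mathcal B$, these take infinitely many values as $b$ varies. So the fibrations $(X_b,\pi_1)$ fall into infinitely many isomorphism classes over $\mathbf C$.

A complex projective K3 surface has only finitely many elliptic fibrations up to automorphism [St]. Hence the surfaces $X_b$ also fall into infinitely many isomorphism classes. ∎
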